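\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Cont}{Cont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Arc spaces and torus actions]{The arc space of a variety with a torus action of small complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the affine toric variety of a cone $\sigma$, Ishii proved that the family of arcs of a lattice point $v$ dominates that of $v'$ exactly when $v'\in v+\sigma$. We extend this to all normal complex affine varieties with a torus action of complexity one, and to those of complexity two which have a non-constant invariant function. The lattice is replaced by a fundamental group, in general non-abelian, and the cone by the monoid generated by the loops of invariant valuations. This solves the generalized Nash problem for invariant valuations on these varieties. The criterion fails in the remaining case of complexity two and in every higher complexity. As a corollary we describe the valuations given by the contact loci of an invariant ideal.
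\end{abstract}

\maketitle

\section{Introduction}

Nash \cite{nash} proposed to study a variety $X$ by comparing families in its arc space $X_\infty$ with divisors over $X$. A divisorial valuation $\nu$ determines an irreducible closed set $C(\nu)\subset X_\infty$, and the generalized Nash problem \cite{ishii2} asks when $C(\nu)\supset C(\nu')$. For the invariant valuations of an affine toric variety, Ishii \cite{ishii} gave the answer: they are the lattice points of the defining cone $\sigma$, and the condition is $\nu'\in\nu+\sigma$. Docampo \cite{docampo} treated determinantal varieties.

The complexity of a torus action is the codimension of a general orbit, so toric varieties have complexity zero. Bourqui, Langlois and Mourtada \cite{BLM} extended Ishii's theorem to the non-rational varieties of complexity one, where wedges lift to a toroidal model. They left the rational case open and described it as a challenge already in dimension two. A surface with the trivial action has complexity two. For surfaces, Fern\'andez de Bobadilla \cite{bob} expressed adjacency by branched coverings of links, and Fern\'andez de Bobadilla, Pe Pereira and Popescu-Pampu \cite{BPP} proved that on a smooth surface it depends only on combinatorial data.

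In this paper we give one criterion for all normal affine varieties with a torus action of complexity at most one, and for those of complexity two with a non-constant invariant function. The lattice of a toric variety is the fundamental group of its torus. In general we use the fundamental group $\Gamma$ of a suitable open set on which the torus acts freely. A small circle in an arc of valuation $\nu$ gives a conjugation-invariant subset $[\nu]\subset\Gamma$, and all these subsets generate a monoid $\Gamma^+$. For invariant divisorial valuations we prove (Theorem \ref{main})
\[
C(\nu)\supset C(\nu')\quad\Longleftrightarrow\quad
[\nu']\ \text{ meets }\ [\nu]\cdot\Gamma^+ .
\]
For a toric variety this is Ishii's condition. In general it reduces to finitely many questions on permutations, and we write it out for rational varieties of complexity one (Corollary \ref{cxone}). The hypothesis on the action cannot be dropped: the criterion fails for $\bA^3$ with the action by scalars (Example \ref{sharp}). As in the toric case, the theorem applies to the embedded Nash problem of Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{ELM}.

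Several ideas are taken from earlier work. Conjugacy classes were attached to arcs by Koll\'ar and N\'emethi \cite{KN}. The passage from Reguera's curve selection lemma \cite{reg1} to families of holomorphic discs follows \cite{bob,BP}. The idea of building the source of a wedge from coverings of the target is in \cite{bob}, and Lemma \ref{hurwitz} is a form of a theorem of Edmonds \cite{edmonds}. The new point is that a relation in $\Gamma$ suffices to produce a wedge.

In \S2 we collect facts on wedges and on loops in a punctured curve. In \S3 we stratify the arc space by lattice points and define $\Gamma$. In \S4 we determine the dominant relation of the strata, and in \S5 we treat contact loci.

The base field is $\bC$, whereas \cite{ishii} allows any characteristic. We study only the families $C(\nu)$, and not families of arcs contained in a proper subvariety.

\section{Basic properties of wedges and loops}

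\begin{defn}
An arc $\Spec K[[t]]\to X$, where $K\supset\bC$ is a field, is \emph{fat} if it is dominant. A fat arc defines a valuation of $\bC(X)$. A \emph{divisorial valuation} is $k\ord_D$, where $D$ is a prime divisor over $X$ and $k\ge0$ is an integer. For such a valuation $\nu$, the closure $C(\nu)\subset X_\infty$ of the set of fat arcs with valuation $\nu$ is irreducible \cite{ishii2}. A \emph{wedge} is a morphism $\Spec K[[s,t]]\to X$. Its \emph{special arc} is obtained by putting $s=0$, and its \emph{generic arc} is the induced arc over $K((s))$.
\end{defn}

\begin{prop}[Reguera]\label{chain}
If $C(\nu)\supset C(\nu')$, there are fat arcs $\alpha_0,\dots,\alpha_r$ such that $\alpha_0$ and $\alpha_r$ are the generic points of $C(\nu')$ and $C(\nu)$, and $\alpha_i,\alpha_{i+1}$ are the special and generic arcs of a wedge for each $i<r$.
\end{prop}

\begin{proof}
The generic point of $C(\nu')$ is a stable point of $X_\infty$. The generizations of a stable point are stable, and chains of them have bounded length \cite{reg2,DEI}. If $\alpha_i\in C(\nu)$ is stable and is not the generic point, the curve selection lemma \cite[Corollary 4.8]{reg1} gives a wedge with special arc $\alpha_i$ and generic arc $\alpha_{i+1}\in C(\nu)\setminus\overline{\{\alpha_i\}}$. This process ends at the generic point of $C(\nu)$. Every generization of a fat arc is fat.
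\end{proof}

\begin{say}\label{curve}
We write $[g]$ for the conjugacy class of an element $g$ of a group. A product of conjugacy classes does not depend on the order of the factors.

Let $E$ be a compact Riemann surface and $P\subset E$ a finite set with at least two points. For $y\in P$, let $g_y\in\pi_1(E\setminus P)$ be a small positive loop around $y$. We consider relations
\begin{equation}\label{rel}
g_{y'}^{a'}\in[g_{y_1}^{a_1}]\cdots[g_{y_r}^{a_r}].
\end{equation}
The only relation among the $g_y$ in homology is $\sum g_y=0$. So there is an integer $e$, the \emph{degree} of \eqref{rel}, such that $\sum_{y_l=y}a_l$ equals $e$ for $y\ne y'$ and equals $e+a'$ for $y=y'$.
\end{say}

\begin{lem}\label{peel}
Assume \eqref{rel} with $r\ge1$, all $a_l>0$ and $a'\ge0$. Then there is an index $l$ with $y_l=y'$ and
$g_{y'}^{a'-a_l}\in\prod_{j\ne l}[g_{y_j}^{a_j}]$.
\end{lem}

\begin{proof}
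If $a'=0$, the degree is positive. Hence some $y_l$ equals $y'$, and we move this factor to the other side.

Let $a'>0$, and let $D$ be a small closed coordinate disc around $y'$. The relation gives a map from a disc with $r$ holes to $E\setminus P$. Filling the holes, we get a smooth map $\varphi$ from the closed unit disc to $E$ with $\varphi^{-1}(P)=\{q_1,\dots,q_r\}$ and $\varphi(q_l)=y_l$. We may take $\varphi$ holomorphic of multiplicity $a_l$ near $q_l$, and equal to $t\mapsto t^{a'}\in D$ near the boundary.

Join $y'$ to another point $y''\in P$ by an embedded path $\lambda$ which meets $D$ in a radius and avoids the rest of $P$. Make $\varphi$ transverse to the interior of $\lambda$. The inverse image of this interior is a one-manifold, oriented by pulling back the coorientation of $\lambda$. Where $\varphi$ is holomorphic, this orientation agrees with that of $\lambda$. Therefore each component which is not a circle starts at a point over $y'$, and ends at a point over $y''$ or on the boundary.

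Since $a'>0$, some component joins a point $q_l$ over $y'$ to the boundary. A thin neighborhood of the union of $q_l$, this component and the boundary is mapped into a topological disc meeting $P$ only in $y'$. The inner boundary of this neighborhood winds $a'-a_l$ times around $y'$, and it encloses exactly the points $q_j$ with $j\neq l$.
\end{proof}

\begin{lem}\label{hurwitz}
Let $r\ge1$ and all $a_l>0$. Then $1\in\prod_l[g_{y_l}^{a_l}]$ if and only if there is a morphism $\psi:\bP^1\to E$ such that $\psi^{-1}(P)$ consists of $r$ points $q_l$, where $\psi(q_l)=y_l$ and $\psi$ has multiplicity $a_l$ at $q_l$.
\end{lem}

\begin{proof}
The ``if'' part is clear. Conversely, the relation gives a smooth map $\varphi:S^2\to E$ which has these fibers over $P$ and is holomorphic near them. Its degree is positive, so $E$ is a sphere. Let $\lambda$ be an embedded path through all points of $P$ with its ends in $P$, and make $\varphi$ transverse to $\lambda\setminus P$. Discard the circles of $\varphi^{-1}(\lambda)$ which contain no $q_l$. What remains is a graph with vertices $q_l$. By the orientation argument above, each edge joins points over the two different ends of a segment of $\lambda\setminus P$. Redefine $\varphi$ on the edge as a homeomorphism onto that segment.

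Regard each connected component of the graph as lying in its own copy of $S^2$, so that its faces are discs. Since $\varphi$ was holomorphic near the vertices, the boundary of each face runs monotonically, say $k$ times, around the boundary of the disc obtained by cutting $E$ along $\lambda$. Extend the map over the face by $t\mapsto t^k$. Each component thus gives a branched covering of $E$ by a sphere.

Two such coverings can be joined into one: slit both along a lift of a short path which avoids $P$ and the branch values, and glue crosswise. The source is again a sphere. After joining all of them, pull back the complex structure of $E$.
\end{proof}

\section{Basic properties of the arc space of a variety with a torus action}

\begin{say}\label{setup}
Let $T$ be a torus with character lattice $M$ and dual lattice $N=\pi_1(T)$. Let $X$ be a normal affine variety with an effective action of $T$. Its complexity is $\dim X-\dim T$. Put $Y_0=\Spec\bC[X]^T$.

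By \cite[Theorems 3.1 and 3.4]{AH} and resolution of singularities,
\[
\bC[X]=\bigoplus_{u\in\sigma^\vee\cap M}H^0(Y,\mathcal O(\fD(u)))\chi^u,
\qquad \fD(u)=\sum_i\min\langle\Delta_i,u\rangle B_i .
\]
Here $Y$ is a smooth variety with a projective morphism $\kappa:Y\to Y_0$ with connected fibers, and $B=\sum B_i$ is a simple normal crossing divisor. The cone $\sigma\subset N_{\mathbb R}$ is pointed, and the $\Delta_i$ are rational polyhedra with recession cone $\sigma$. The divisor $\fD(u)$ is semiample, and it is big for $u$ in the interior of $\sigma^\vee$. The variety $\widetilde X=\Spec_Y\bigoplus_u\mathcal O(\fD(u))$ is proper and birational over $X$, and contains
\[
U=(Y\setminus B)\times T
\]
as an open subset. We are free to blow up $Y$, pulling back $\fD$, and to add to $B$ components with $\Delta_i=\sigma$.
\end{say}

\begin{defn}
A \emph{stratum} of $Y$ is a connected component of the set of points which lie on prescribed $B_i$ and on no others. A \emph{contact type} $m$ consists of a stratum $S(m)$ and integers $m_i$, positive if $S(m)\subset B_i$ and zero otherwise. An arc $\varphi$ of $Y$ has contact type $m$ if $\varphi(0)\in S(m)$ and $\ord\varphi^*B_i=m_i$ for all $i$. If moreover $\gamma\in T(K((t)))$ has order $v\in N$, we say that the point $(\varphi,\gamma)\in U(K((t)))$ has \emph{type} $(m,v)$. The set of \emph{lattice points} is
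\[
\Lambda=\Big\{(m,v)\ \Big|\ v\in N\cap\Big(\sigma+\sum_i m_i\Delta_i\Big)\Big\}.
\]
For $\nu=(m,v)\in\Lambda$, define
\[
\val_\nu\Big(\sum_u f_u\chi^u\Big)=\min_u\big(\val_m(f_u)+\langle v,u\rangle\big),
\]
where $\val_m$ is the monomial valuation along $S(m)$ with weights $m_i$. This is a $T$-invariant divisorial valuation, and we identify it with $\nu$.
\end{defn}

\begin{prop}\label{strata}
\begin{enumerate}
\item[(i)] A point of $U(K((t)))$ extends to an arc of $X$ if and only if it has a type belonging to $\Lambda$.
\item[(ii)] The set $X_\infty(\nu)$ of arcs so obtained from points of type $\nu$ has closure $C(\nu)$.
\item[(iii)] Any finitely many invariant divisorial valuations over $X$ are lattice points for a suitable $(Y,B)$ and for all its blow-ups and enlargements.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By properness we may replace $X$ by $\widetilde X$. Let $x_i$ be a local equation of $B_i$. Locally over $Y$, the algebra of $\widetilde X$ is generated by the monomials $\chi^u\prod x_i^{n_i}$ with $u\in\sigma^\vee\cap M$ and $n_i+\min\langle\Delta_i,u\rangle\ge0$. They all have non-negative order exactly when $\langle v,u\rangle\ge\sum m_i\min\langle\Delta_i,u\rangle$ on $\sigma^\vee$. This means $(m,v)\in\Lambda$.

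(ii) The arcs $\varphi$ of contact type $m$ form an irreducible set, whose generic point has valuation $\val_m$. The set $X_\infty(\nu)$ is the image of its product with $T_\infty$ under $(\varphi,\gamma)\mapsto(\varphi,t^v\gamma)$. At the generic point, the coordinates of $\gamma(0)$ are algebraically independent over the field of $\varphi$, so the valuation is $\val_\nu$. Conversely, every fat arc with this valuation has type $\nu$.

(iii) An invariant valuation is determined by its restriction to $\bC(Y)$ and its values on the $\chi^u$, through the formula for $\val_\nu$. The restriction of a divisorial valuation has the form $k\ord_D$ with $k\geq 0$. Blow up $Y$ until $D$ appears, and put $D$ into $B$.
\end{proof}

\begin{say}\label{adapted}
From now on we assume:
\begin{itemize}
\item[$(*)$] the complexity is at most one, or it is two and $\bC[X]^T\ne\bC$.
\end{itemize}
Then $\dim Y\le2$, and the fibers of $\kappa$ have dimension at most one.

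Let $\nu=(m,v)$ and $\nu'=(m',v')$ be lattice points, and let $W$ be the closure of $\kappa(S(m'))$. Let $o$ be a general closed point of $W$, and put $F=\kappa^{-1}(o)$. We call $(Y,B)$ \emph{adapted} if the following hold.
\begin{itemize}
\item[(a)] If $Y$ is a surface and $W$ is a point, then $F\subset B$.
\item[(b)] Each irreducible curve $E\subset F$ has at least two points on the components of $B$ other than $E$.
\end{itemize}
Any two invariant divisorial valuations have an adapted pair. Indeed, apply Proposition \ref{strata}(iii), arrange (a) by enlarging $B$ and blowing up, and then add two general hyperplane sections to $B$.
\end{say}

\begin{defn}\label{order}
Let $(Y,B)$ be adapted, and let $\Omega$ be a regular neighborhood of $F$ in $(Y,B)$. Thus $\Omega$ is a coordinate polydisc if $F$ is a point, and $\Omega=Y$ if $F=Y$. Otherwise it is a plumbing of disc bundles over the components of $F$, in which the other branches of $B$ are fibers. Put
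\[
\Gamma=\pi_1\big((\Omega\setminus B)\times T\big)=\pi_1(\Omega\setminus B)\times N .
\]
A convergent arc of type $\nu_1=(m_1,v_1)\in\Lambda$ centered over $\Omega$ maps a small circle to a loop, which we call a \emph{loop of type $\nu_1$}. It is the product of $v_1$ and of the meridians of the $B_i$, raised to the powers $(m_1)_i$. Its conjugacy class depends only on $\nu_1$ and on the component of $S(m_1)\cap\Omega$ containing the center.

Let $[\nu_1]\subset\Gamma$ be the union of these classes, and let $\Gamma^+$ be the monoid generated by all $[\nu_1]$ with $\nu_1\in\Lambda$. We write $\nu\le\nu'$ if $[\nu']$ meets $[\nu]\cdot\Gamma^+$.
\end{defn}

\section{The dominant relation of the strata}

We keep the notation of \ref{adapted}, with $(Y,B)$ adapted. Until Theorem \ref{main} we assume that $W=\{o\}$.

\begin{prop}\label{necessary}
If $C(\nu)\supset C(\nu')$, then $\nu\le\nu'$.
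\end{prop}

\begin{proof}
Let $\alpha_0,\dots,\alpha_r$ be as in Proposition \ref{chain}, with types $\nu_i=(m_i,v_i)$. It suffices to prove $[\nu_i]\subset[\nu_{i+1}]\cdot\Gamma^+$. Fix a component $S$ of $S(m_i)\cap\Omega$.

Let $Z\subset Y$ be the closure of the center of $\alpha_i$. It meets $F$, because $\alpha_i$ specializes to $\alpha_0$ and $\kappa$ is proper. We claim that $Z\cap S$ has points arbitrarily near $F$. This is clear if $S(m_i)\cap\Omega$ is connected. Otherwise $Y$ is a surface and $S(m_i)$ is a curve which, by (a), is disjoint from $F$. Then $Z$ is the closure of this curve, and the claim follows.

Types are determined by the orders of finitely many rational functions. So there are non-zero $h_1,\dots,h_n\in\bC[X]$ such that $\{\prod h_j\neq0\}$ is identified with an open subset of $U$, and such that the type of an arc is determined by the orders of the $h_j$ whenever these are finite.

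The varieties and functions in question are defined over a countable algebraically closed field $k_0\subset\bC$. The wedge joining $\alpha_i$ to $\alpha_{i+1}$ is defined over a countable extension $K_0$ of $k_0$. Choose a point $y\in Z\cap S$ which is generic in $Z$ over $k_0$, and so near $F$ that $\kappa^{-1}(\kappa(y))\subset\Omega$. Embed $K_0$ in $\bC$ over $k_0$ so that the center of the special arc becomes $y$. We obtain a wedge $\Phi$ over $\bC$ with
\[
h_j\circ\Phi=t^{d_j}f_j(s,t),\qquad d_j=\ord\alpha_{i+1}^*h_j,\qquad f_j(s,0)\ne0 .
\]
Apply Artin's approximation theorem \cite{artin} to these equations and those of $X$. We may then assume that $\Phi$ converges, keeping the same $d_j$ and the same type and center of the special arc.

Fix a small $\varepsilon>0$, and let $s\neq0$ be much smaller. The restriction of $\Phi(s,\cdot)$ to $|t|\le\varepsilon$ lifts to a holomorphic disc in $\widetilde X$ lying over $\Omega$. Its boundary is homotopic in $(\Omega\setminus B)\times T$ to that of $\Phi(0,\cdot)$, which is the loop of type $\nu_i$ given by $S$. Its germ at $0$ has type $\nu_{i+1}$. It leaves $U$ at finitely many other points, where its germs have types in $\Lambda$. Hence the boundary lies in $[\nu_{i+1}]\cdot\Gamma^+$.
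\end{proof}

For the converse, we first cut a relation in $\Gamma$ into relations on the components of $F$. We then glue the corresponding coverings into a wedge.

\begin{say}\label{plumb}
Until the end of Lemma \ref{realize}, let $Y$ be a surface and $F\subset B$ a curve. A \emph{corner} is a double point of $B$ on $F$. For a component $E$ of $F$, let $P_E$ be its set of corners. Let $L_E$ be the normal circle bundle over the complement in $E$ of small discs around $P_E$. Then $\Omega\setminus B$ has the homotopy type of the union $L$ of the $L_E$, glued along the boundary tori at the corners where two components of $F$ meet \cite{mumford}.

Let $h_E$ be the meridian of $E$, and let $\mu_y$ be the meridian of the other component of $B$ at $y\in P_E$. Then $\pi_1(L_E)\simeq\bZ h_E\times\pi_1(E\setminus P_E)$, the element $\mu_y$ projects to $g_y$, and $\sum_y\mu_y=-(E^2)h_E$ in homology.

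An element $h_E^n\mu_y^a$ is called a \emph{class at $y$}, with \emph{exponents} $(n,a)$ on $E$. The exponents are interchanged if we read the class on the other component. For a divisor $D$ supported on $B$, put $D(h_E^n\mu_y^a)=nd+ad'$, where $d$ and $d'$ are the coefficients in $D$ of $E$ and of the other component.

Let $c'$ and $c_l$ be classes at $y'$ and $y_l$, with exponents $(n',a')$ and $(n_l,a_l)$. By the above description, $c'\in\prod[c_l]$ holds in $\pi_1(L_E)$ if and only if \eqref{rel} holds and its degree $e$ satisfies
\begin{equation}\label{fiber}
n'=\sum n_l-e\,E^2 .
\end{equation}
In that case
\begin{equation}\label{inter}
D(c')=\sum D(c_l)-e\,D\cdot E .
\end{equation}

Now fix a component $E_0$ of $F$, an integer $k>0$, and a relation
\begin{equation}\label{global}
h_{E_0}^k\in[c_0]\cdots[c_r]\quad\text{in }\pi_1(L),
\end{equation}
where each $c_l$ is the loop of an arc of some contact type $m_l$. We call the $c_l$ \emph{leaves}. Each leaf is a class with non-negative exponents at some corner. A leaf which is a power of $h_E$ may be placed at any corner of $E$.
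\end{say}

\begin{defn}
We define trees and branches by simultaneous induction.

A \emph{branch for $E$} is either a leaf at a corner of $E$, or a tree on another component whose class lies at a corner of $E$.

A \emph{tree on $E$} consists of finitely many branches for $E$, together with a class at a corner where $E$ meets another component of $F$. This class must have exponents $(n,-b)$ on $E$ with $b>0$, and must be a product of conjugates in $\pi_1(L_E)$ of the classes of the branches.
\end{defn}

\begin{lem}\label{positive}
The class of a tree has $n>0$. Hence the exponents $(n_l,a_l)$ on $E$ of a branch for $E$ satisfy $a_l\ge0$, and $a_l>0$ unless the branch is a leaf.
\end{lem}

\begin{proof}
Take a non-zero function on $Y_0$ vanishing at $o$, and let $D$ be the part supported on $F$ of its divisor on $Y$. Every component $E$ of $F$ has a positive coefficient in $D$, and $D\cdot E\le0$. We prove by induction that the class $c$ of a tree satisfies $D(c)\ge0$ and $n>0$.

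By induction, its branches have $a_l\ge0$ and $D(c_l)\ge0$. So the degree of the relation is at least $b$, and \eqref{inter} gives $D(c)\ge0$. Both components through the corner of $c$ have positive coefficients in $D$, and $b>0$. Therefore $n>0$.
\end{proof}

\begin{lem}\label{cut}
There are branches for $E_0$, containing each of the leaves $c_0,\dots,c_r$ exactly once, such that $h_{E_0}^k$ is a product of conjugates of their classes in $\pi_1(L_{E_0})$.
\end{lem}

\begin{proof}
The relation \eqref{global} gives a smooth map from a disc with $r+1$ holes to $L$. We may assume that the outer boundary is mapped into the interior of $L_{E_0}$, and each other boundary into the interior of some $L_E$. We may also assume that the map is transverse to the gluing tori. The inverse image of these tori is a union of circles, which cut the disc into regions, each mapped into one $L_E$. Each circle, oriented counterclockwise, gives a class $c$ at a corner $y$.

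We claim that $c$ is a product of classes at $y$ of leaves and trees, which together contain exactly the leaves inside the circle. We argue from the innermost circles outwards.

Suppose that the region just inside the circle is mapped to $L_E$. By induction, $c$ is a product of conjugates in $\pi_1(L_E)$ of classes of leaves and trees at corners of $E$. Replace each tree on $E$ among them by its branches. Now all factors are branches for $E$, so they have $a_l\ge0$.

Suppose that the second exponent of $c$ is non-negative and that some $a_l$ is positive. Apply Lemma \ref{peel} to the factors with $a_l>0$. Together with \eqref{fiber}, it gives a factor $c''$ at $y$ such that $c\,c''^{-1}$ is a product of conjugates of the other factors. Set this branch aside, replace $c$ by $c\,c''^{-1}$, and repeat.

The process stops in one of two ways. If the second exponent has become negative, the remaining branches form a tree on $E$ with class at $y$. Otherwise the remaining branches are leaves which are powers of the central element $h_E$, and we place them at $y$. This proves the claim.

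Finally, apply the claim to the inner circles of the outermost region, and replace the trees on $E_0$ by their branches.
\end{proof}

\begin{defn}
At a point $y\in E$ we use analytic coordinates $(x,z)$ with $E=\{x=0\}$, and with $B=\{xz=0\}$ if $y$ is a corner. A \emph{cap} at $y$, of order $d\geq1$ and exponents $(n,a)$ with $a\ge1$, is a holomorphic map $\varphi$ from a punctured neighborhood of $0\in\bC^2$ to $Y$ such that, near $\{s=0,\ t\ne0\}$,
\[
x\circ\varphi=s^dt^nu_1,\qquad z\circ\varphi=t^au_2 .
\]
Here the $u_i$ are holomorphic, and each $u_i(0,t)$ extends to a unit at $t=0$.

A cap comes with finitely many distinct \emph{marked curves}. These are smooth germs through $0$, transverse to $\{s=0\}$, which together with $\{s=0\}$ cover $\varphi^{-1}(B)$. The contact type of a marked curve is that of $\varphi$ on a transverse disc at a point of the curve other than $0$.
\end{defn}

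\begin{lem}\label{glue}
Let $R=\bP^1$, and let $\psi:R\to E$ have degree $e>0$. Let $q_0,q_1,q_2,\dots$ be finitely many distinct points of $R$, including all points over corners. For each $j\ge1$, let a cap at $\psi(q_j)$ be given, of order $d$ and exponents $(n_j,a_j)$, where $a_j$ is the multiplicity of $\psi$ at $q_j$. Assume that
\[
n:=\sum_{j\ge1} n_j-eE^2>0,\qquad d=\ell n\ \text{ with }\ell\in\bZ .
\]
Let $b$ be the multiplicity of $\psi$ at $q_0$. In the coordinates at $\psi(q_0)$, put
\[
\theta(\zeta,\eta)=(\zeta^n,\ \eta^b+\omega(\zeta)),
\]
where $\omega\in\zeta\bC\{\zeta\}$, and $\omega=0$ if $\psi(q_0)$ is a corner.

Then there is a holomorphic map $\varphi$ from a punctured neighborhood of $0\in\bC^2$ to $Y$ with the following properties.
\begin{enumerate}
\item[(i)] Near $\{s=0,\ t\neq0\}$ we have $\varphi=\theta(tu_1,s^\ell u_2/t)$, where $u_1,u_2$ are invertible convergent series in $s$ and $s^\ell/t$.
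\item[(ii)] Outside $\{s=0\}$, the set $\varphi^{-1}(B)$ is contained in distinct curves $t=\rho_l(s)$ with $\rho_l(0)=0$. They correspond bijectively to the marked curves of the given caps, with the same contact types.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Step 1.} We construct a surface around $R$ with a map to $Y$.

Attach a chart to each point of $R$. At $q_j$ with $j\geq 1$, take the given cap. At a point other than the $q_j$, where $\psi$ has multiplicity $a$, take the cap $(s^d,t^a)$. At $q_0$, take $(s,t)\mapsto\theta(s^\ell/t,t)$. This last map is defined where $|s^\ell/t|$ is small, and near $\{s=0,\ t\ne0\}$ it has the form of a cap of order $d$ and exponents $(-n,b)$. Identify the curve $\{s=0\}$ of each chart with a disc in $R$, in such a way that its map to $E$ becomes $\psi$.

The pull-back to $R$ of the normal bundle of $E$ has degree $eE^2$. So it has a meromorphic section $g$ with divisor $\sum_{j\ge1} n_jq_j-nq_0$. Each chart gives a local section $(x/s^d)|_{s=0}\,\partial/\partial x$ with the same divisor. After multiplying $s$ by a unit, we may assume that this section is $g$.

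Cover $R$ by finitely many of the discs, so that each $q_j$ and each ramification point lies in only one of them. At a point of an overlap, choose coordinates $(x,z)$ at its image in $E$. On either chart, $z$ and a $d$-th root of $x$ are local coordinates. Both charts give the section $g$. Hence there is a unique germ of an isomorphism between them over $Y$ which is the identity on $R$ and preserves $ds|_R$. By uniqueness, these isomorphisms satisfy the cocycle condition.

The charts therefore glue to a germ $\Sigma$ of a smooth surface along $R$, and $ds$ trivializes the conormal bundle of $R$.

{\bf Step 2.} We contract $R$.

By Kodaira's theorem \cite{kodaira}, a smooth rational curve with trivial normal bundle is a fiber of a fibration of a neighborhood. As $\bP^1$ is rigid, we may assume that $\Sigma$ is the product of a disc and $\bP^1$, with new coordinates $(s,\tau)$ and $R=\{s=0\}$.

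Write $(\xi,\eta)$ for the original coordinates of the chart at $q_0$, and choose $\tau$ so that $\{\eta=0\}=\{\tau=\infty\}$. Then $\xi/s$ and $\eta\tau$ are units at $q_0$. Define $\varphi(s,t)$ as the image in $Y$ of the point $(s,\tau)$ with $\tau=t/s^\ell$.

Fix a large constant $A$, and let $(s,t)\ne0$ be small. If $|\tau|\le A$, then $s\ne0$. In this region $\varphi$ is defined, and takes values in $B$ only on the marked curves. If $|\tau|\ge A$, then $\xi^\ell/\eta=tu_1$ is small and non-zero, and $\eta=s^\ell u_2/t$. So $\varphi$ is defined here too, satisfies (i), and avoids $B$ for $s\ne0$.

Finally, a marked curve is a graph $\tau=\tau_l(s)$, and it becomes the curve $t=s^\ell\tau_l(s)$. This proves (ii).
\end{proof}

\begin{lem}\label{realize}
Let $\varphi_0$ be a convergent arc of $Y$ which has contact order $k$ with $E_0$ and is centered outside a certain finite subset of $E_0$. Then $\varphi_0(t)=\varphi(0,t)$ for a holomorphic map $\varphi$ from a punctured neighborhood of $0\in\bC^2$ to $Y$ with the following property. There are distinct curves $t=\rho_l(s)$ through $0$, of contact types $m_l$ $(l=0,\dots,r)$, whose union contains $\varphi^{-1}(B)$.
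\end{lem}

\begin{proof}
We first prove the following by induction. Every branch for $E$ with exponents $(n_l,a_l)$, $a_l>0$, has caps with these exponents, of all sufficiently divisible orders $d$, whose marked curves correspond to its leaves and have their contact types.

For a leaf, take $(s^dt^{n_l},t^{a_l})$ with the marked curve $t=0$.

Now consider a tree on $E$ with exponents $(n,-b)$ at $y$. Its relation gives $1\in[g_y^b]\prod_{a_l>0}[g_{y_l}^{a_l}]$. Lemma \ref{hurwitz} provides $\psi:\bP^1\to E$, with a point $q_0$ of multiplicity $b$ over $y$ and one point for each branch with $a_l>0$. At the latter points we use the caps given by induction. Each branch with $a_l=0$ is a leaf. We place it at a further unramified point, with the cap $(s^dt^{n_l},t)$ and the marked curve $t=0$.

By \eqref{fiber} and Lemma \ref{positive}, we can apply Lemma \ref{glue} for all sufficiently divisible $\ell$. It gives a map with
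\[
z\circ\varphi=s^{\ell b}t^{-b}u_2^b,\qquad x\circ\varphi=t^nu_1^n .
\]
This is a cap for the other component through $y$, of order $\ell b$ and exponents $(-b,n)$, as required.

Now take the branches for $E_0$ given by Lemma \ref{cut}. After a reparametrization, $\varphi_0=(t^k,\omega(t))$. If all $a_l$ vanish, these branches are leaves with $\sum n_l=k$, and we take $\varphi=(\prod_l(t-ls)^{n_l},\omega(t))$.

Otherwise, Lemma \ref{hurwitz} gives $\psi:\bP^1\to E_0$. Assume that $\varphi_0(0)$ is neither a corner nor a critical value of $\psi$, and choose $q_0$ over it. Place the caps as before, and apply Lemma \ref{glue} with $n=k$, $b=1$ and this $\omega$. By (i), $\varphi(0,t)=\varphi_0(u_1(0,0)t)$, and it remains to rescale $t$.
\end{proof}

\begin{prop}\label{sufficient}
If $\nu\le\nu'$, then $C(\nu)\supset C(\nu')$.
\end{prop}

\begin{proof}
A loop of type $\nu'$ is a product of loops of types $\nu_l=(m_l,v_l)\in\Lambda$ $(l=0,\dots,r)$, where $\nu_0=\nu$. In particular $v'=\sum v_l$. We claim that the conclusion of Lemma \ref{realize} holds for a Zariski dense set of arcs $\varphi_0$ of contact type $m'$.

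Let $Y$ be a surface. Blowing up a double point of $B$ changes neither the group nor the loops, and preserves (a) and (b). After finitely many such blow-ups, $S(m')$ is open in a component $E_0$ of $F$, and Lemma \ref{realize} applies.

If $Y$ is a curve, apply the surface case to $Y\times\bA^1\to Y_0\times\bA^1$, with the divisor $B\times\bA^1+Y\times\{0\}$ and the point $(o,0)$. Here we multiply both sides of the relation by the meridian of $Y\times\{0\}$. Then project to $Y$. If $Y$ is a point, take $\rho_l(s)=ls$. This proves the claim.

For a convergent arc $\gamma$ of $T$, put
\[
\Phi(s,t)=\Big(\varphi(s,t),\ \gamma(t)\prod_l(t-\rho_l(s))^{v_l}\Big).
\]
Fix a small $\varepsilon>0$. For small $s\ne0$, the map $\Phi(s,\cdot)$ on $|t|\le\varepsilon$ has values in $U$ outside the points $\rho_l(s)$, and has type $\nu_l$ at $\rho_l(s)$. By Proposition \ref{strata}(i), it is a holomorphic map to $X$. The same holds for $\Phi(0,t)=(\varphi_0,t^{v'}\gamma)$.

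As $s\to0$, the maps $\Phi(s,\cdot)$ converge to $\Phi(0,\cdot)$ on $|t|=\varepsilon$. Since $X$ is affine, they converge on the whole disc by the maximum principle. So the arcs $\Phi(s,t+\rho_0(s))$, which lie in $X_\infty(\nu)$, converge coefficientwise to $(\varphi_0,t^{v'}\gamma)$. Thus $C(\nu)$ contains a dense subset of $C(\nu')$.
\end{proof}

We now drop the assumption that $W$ is a point.

\begin{thm}\label{main}
Let $X$ be a normal affine variety with an effective action of a torus $T$. Assume that the complexity is at most one, or that it is two and $\bC[X]^T\ne\bC$. Let $\nu,\nu'$ be $T$-invariant divisorial valuations over $X$, and let $(Y,B)$ be any adapted pair. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $C(\nu)\supset C(\nu')$;
\item[(ii)] in $\Gamma$, some loop of type $\nu'$ is the product of a loop of type $\nu$ and of finitely many loops whose types lie in $\Lambda$.
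\end{enumerate}
\end{thm}

\begin{proof}
If $W$ is a point, this is Propositions \ref{necessary} and \ref{sufficient}. Let $\delta=\dim W>0$. Since $o$ is general, there are two cases.

If $\dim Y_0=\dim Y$, then $F$ is a general point of $S(m')$. Choose divisors $H_1,\dots,H_\delta$ which complete the components of $B$ through $F$ to a system of coordinate divisors. Otherwise $Y$ is a surface, $Y_0$ is a curve, and $F$ is a smooth fiber transverse to $B$. In this case put $H_1=F$.

Replace $Y_0$ by an affine neighborhood of $o$ over which $B+\sum H_j$ has simple normal crossings. Topologically, $(\Omega,B)$ is a product with a polydisc whose coordinate hyperplanes are the $H_j$. Therefore adding the $H_j$ to $B$ replaces $\Gamma$, $\Gamma^+$ and $[\nu]$ by $\Gamma\times\bZ^\delta$, $\Gamma^+\times\bN^\delta$ and $[\nu]\times\{0\}$.

For a component $S$ of $S(m')\cap F$, let $\nu'_S$ be the lattice point with stratum $S$, multiplicity one along each $H_j$, and the remaining data of $\nu'$. Then (ii) holds if and only if $\nu\le\nu'_S$ for some $S$. By the case already proved, $\nu\le\nu'_S$ is equivalent to $C(\nu)\supset C(\nu'_S)$. As $C(\nu'_S)\subset C(\nu')$, we see that (i) implies (ii).

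Conversely, by the product structure, the relation $\nu\le\nu'_S$ persists when $o$ moves in a Euclidean neighborhood in $W$ and $S$ moves with it. The resulting sets $C(\nu'_S)$ have a Zariski dense union in $C(\nu')$. So (ii) implies (i).
\end{proof}

Condition (i) may be checked on an invariant affine neighborhood of the center of $\nu'$, which exists by Sumihiro's theorem. So the theorem covers all normal varieties of complexity at most one, affine or not. Taking $T$ trivial, it also covers all pairs of divisorial valuations on a normal surface.

\begin{exmp}
If $X$ is toric, then $Y$ is a point, $\Gamma=N$ and $\Gamma^+=\sigma\cap N$. Condition (ii) is $v'\in v+\sigma$, which is the criterion of \cite{ishii}. We may also let a subtorus of codimension one act on $X$. The theorem then compares all divisorial valuations invariant under this subtorus.
\end{exmp}

Let $Y=\bP^1$, and let $B$ be a finite set with at least two points. We write a lattice point as $(y,a,v)$, with $y\in B$, $a\ge0$ and $v\in\sigma+a\Delta_y$. The point $y$ is irrelevant when $a=0$. The following is the case left open in \cite{BLM}.

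\begin{cor}\label{cxone}
We have $C(y_0,a_0,v_0)\supset C(y',a',v')$ if and only if there are further lattice points $(y_l,a_l,v_l)$ $(l=1,\dots,r)$ and a subset $J\subset\{l\mid 0\le l\le r,\ a_l>0\}$ with the following properties. Put $b=\sum_{l\notin J}a_l-a'$.
\begin{enumerate}
\item[(1)] We have $\sum_{l=0}^r v_l=v'$, and $y_l=y'$ whenever $l\notin J$ and $a_l>0$.
\item[(2)] Either $J=\emptyset$ and $b=0$, or $b>0$ and there is a morphism $\bP^1\to Y$ whose points over $B$ are exactly the following: one of multiplicity $a_l$ over $y_l$ for each $l\in J$, and one of multiplicity $b$ over $y'$.
\end{enumerate}
\end{cor}

\begin{proof}
Here $\Gamma=\pi_1(\bP^1\setminus B)\times N$, and (ii) says that $v'=\sum v_l$ and $g_{y'}^{a'}\in\prod[g_{y_l}^{a_l}]$. Remove factors by Lemma \ref{peel} until the exponent of $g_{y'}$ is negative or no factor with $a_l>0$ is left. Let $J$ index the remaining factors with $a_l>0$, and apply Lemma \ref{hurwitz}. Conversely, (2) gives $g_{y'}^{-b}\in\prod_{l\in J}[g_{y_l}^{a_l}]$, and we multiply by the other factors.
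\end{proof}

\begin{rem}
Condition (ii) can always be decided by a finite search. As in the proofs above, we reduce to the situation of \ref{plumb}, where (ii) means that branches as in Lemma \ref{cut} exist for suitable $\nu_l$. Let $G=\sum eE$, summed over all the relations occurring there. By \eqref{inter},
\[
G\cdot E\ge-m'_E\quad(E\subset F),\qquad
G\cdot\fD(u)\le\langle v',u\rangle-\sum_i m'_i\min\langle\Delta_i,u\rangle .
\]
The intersection form on $F$ is negative definite, or negative semidefinite with kernel spanned by the full fiber. In the latter case $\fD(u)$ is positive on the fiber for interior $u$. So only finitely many $G\ge0$ occur. This bounds the trees and the $m_l$, and then the non-zero $v_l$, since $\sigma$ is pointed. By Riemann's existence theorem, the existence of each covering in Lemma \ref{hurwitz} is a question on permutations of $e$ letters.
\end{rem}

\begin{exmp}
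Let $\bC^*$ act on $\bA^2$ with weights $(2,3)$. Let $\nu$ be $j$ times the order along $x^3=y^2$, and let $\nu'$ be the monomial valuation with weights $(2k,3k)$, where $j,k\geq1$. The inequality $\nu(f)\le\nu'(f)$ holds for all polynomials $f$ exactly when $j\le6k$. For toric valuations such an inequality would be equivalent to dominance.

Take the coordinate $x^3/y^2$ on $Y=\bP^1$, and $\chi=y/x$. Then $\Delta_0,\Delta_\infty,\Delta_1$ are the half-lines starting at $-\frac13,\frac12,0$. We have $\nu=(1,j,0)$, while $\nu'$ has $a'=0$ and $v'=k$.

By \cite{stothers}, there are coprime polynomials $f,g$ of degrees $2k,3k$ with $\deg(f^3-g^2)=k+1$. The function $f^3/g^2$ gives
\[
1\in[g_1^{5k-1}]\,[g_1]^{k+1}\,[g_0^3]^{2k}\,[g_\infty^2]^{3k}.
\]
Using the lattice points $(1,1,0)$, $(0,3,-1)$ and $(\infty,2,1)$, we get $C(\nu)\supset C(\nu')$ for $j<5k$. For $j\geq5k$ there is no inclusion, because the two sets have codimensions $j$ and $5k$.
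\end{exmp}

\begin{exmp}\label{sharp}
The assumption $(*)$ cannot be removed. Let $\bC^*$ act on $X=\bA^3$ by scalars, so that $Y=F=\Omega=\bP^2$. Let $B$ consist of a smooth cubic $\{f=0\}$ and a transverse line $\{x=0\}$. Then $U=\{xf\ne0\}$. Since $B$ is nodal, $\Gamma$ is abelian \cite{deligne}, and the winding numbers of $x$ and $f$ identify it with $\bZ^2$.

Let $\nu=3\ord_{\{f=0\}}$, and let $\nu'$ be the order at the origin. Their loops are $(0,3)$ and $(1,3)$, and $(1,0)$ is the loop of $\ord_{\{x=0\}}$. So (ii) holds. But $C(\nu)$ and $C(\nu')$ are distinct irreducible cylinders, both of codimension $3$, so (i) fails. Products with affine spaces, on which $\bC^*$ acts trivially, give such examples in every higher complexity.
\end{exmp}

\section{Contact loci of an invariant ideal}

For a non-zero ideal $\fa\subset\bC[X]$ and an integer $p>0$, let $\Cont^p(\fa)$ be the set of arcs along which $\fa$ has order $p$. The embedded Nash problem \cite{ELM} asks for the valuations given by its irreducible components. A component gives a valuation when it is \emph{fat}, that is, when its generic point is a fat arc.

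Let $X$ satisfy $(*)$, and let $\fa$ be invariant, with generators $f_j\chi^{u_j}$. Choose $(Y,B)$ so that $B$ contains the zeros and poles of the $f_j$, and put
\[
V(\fa,p)=\Big\{(m,v)\in\Lambda\ \Big|\ \min_j\Big(\sum_im_i\ord_{B_i}f_j+\langle v,u_j\rangle\Big)=p\Big\}.
\]
By Theorem \ref{main}, the relation $\le$ of Definition \ref{order} is an order on the invariant divisorial valuations. It does not depend on the adapted pair used to compare two of them.

\begin{thm}
The fat irreducible components of $\Cont^p(\fa)$ are the sets $C(\nu)\cap\Cont^p(\fa)$, where $\nu$ runs through the minimal elements of $V(\fa,p)$ with respect to $\le$. Distinct minimal elements give distinct components.
\end{thm}

\begin{proof}
The order of $\fa$ along an arc of type $\nu$ is the minimum in the definition of $V(\fa,p)$. So $X_\infty(\nu)$ is contained in $\Cont^p(\fa)$ if $\nu\in V(\fa,p)$, and is disjoint from it otherwise.

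The generic point of a fat component lies in some $X_\infty(\nu)$. By Proposition \ref{strata}(ii), that component is $C(\nu)\cap\Cont^p(\fa)$. Moreover, every component which contains a fat arc is fat. Hence the fat components correspond to the maximal sets among the $C(\nu)$ with $\nu\in V(\fa,p)$, and Theorem \ref{main} applies.
\end{proof}

For a toric variety these are the valuations found in \cite[\S5]{ishii}.

\begin{thebibliography}{99}

\bibitem{AH} K. Altmann and J. Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006), 557--607.

\bibitem{artin} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

\bibitem{BLM} D. Bourqui, K. Langlois and H. Mourtada, \emph{The Nash problem for torus actions of complexity one}, arXiv:2203.13109.

\bibitem{DEI} T. de Fernex, L. Ein and S. Ishii, \emph{Divisorial valuations via arcs}, Publ. Res. Inst. Math. Sci. 44 (2008), 425--448.

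\bibitem{deligne} P. Deligne, \emph{Le groupe fondamental du compl\'ement d'une courbe plane n'ayant que des points doubles ordinaires est ab\'elien (d'apr\`es W. Fulton)}, S\'eminaire Bourbaki 1979/80, expos\'e 543.

\bibitem{docampo} R. Docampo, \emph{Arcs on determinantal varieties}, Trans. Amer. Math. Soc. 365 (2013), 2241--2269.

\bibitem{edmonds} A. Edmonds, \emph{Deformation of maps to branched coverings in dimension two}, Ann. of Math. 110 (1979), 113--125.

\bibitem{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004), 1229--1244.

\bibitem{bob} J. Fern\'andez de Bobadilla, \emph{Nash problem for surface singularities is a topological problem}, Adv. Math. 230 (2012), 131--176.

\bibitem{BP} J. Fern\'andez de Bobadilla and M. Pe Pereira, \emph{The Nash problem for surfaces}, Ann. of Math. 176 (2012), 2003--2029.

\bibitem{BPP} J. Fern\'andez de Bobadilla, M. Pe Pereira and P. Popescu-Pampu, \emph{On the generalized Nash problem for smooth germs and adjacencies of curve singularities}, Adv. Math. 320 (2017).

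\bibitem{ishii} S. Ishii, \emph{The arc space of a toric variety}, J. Algebra 278 (2004), 666--683.

\bibitem{ishii2} S. Ishii, \emph{Maximal divisorial sets in arc spaces}, Adv. Stud. Pure Math. 50 (2008), 237--249.

\bibitem{kodaira} K. Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. 75 (1962), 146--162.

\bibitem{KN} J. Koll\'ar and A. N\'emethi, \emph{Holomorphic arcs on singularities}, Invent. Math. 200 (2015), 97--147.

\bibitem{mumford} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem{nash} J. F. Nash, \emph{Arc structure of singularities}, Duke Math. J. 81 (1995), 31--38.

\bibitem{reg1} A. J. Reguera, \emph{A curve selection lemma in spaces of arcs and the image of the Nash map}, Compos. Math. 142 (2006), 119--130; corrigendum, ibid. 157 (2021).

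\bibitem{reg2} A. J. Reguera, \emph{Towards the singular locus of the space of arcs}, Amer. J. Math. 131 (2009), 313--350.

\bibitem{stothers} W. W. Stothers, \emph{Polynomial identities and Hauptmoduln}, Quart. J. Math. Oxford 32 (1981), 349--370.

\end{thebibliography}

\end{document}
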